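\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\title{Sharp asymptotics and conformal covariance of graph distance\\ for three-dimensional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
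\begin{document}
\maketitle

\begin{abstract}
Let $\gamma_3=2\theta$ be the least dimension of a curve that joins the endpoints of a three-dimensional Brownian path inside its range. We prove that the number of arcs of diameter $\eps$ needed to join two points of the range, multiplied by $\eps^{\gamma_3}$, converges almost surely to a geodesic metric, with a polynomial error. This metric depends only on the range as a set, and it is covariant under all M\"obius transformations. Graph distance on the trace of simple random walk converges to a multiple of it under the pure power normalization $N^{-\theta}$, again with a polynomial error. In particular, the expected distance between the endpoints of an $N$-step walk is $cN^\theta(1+O(N^{-\delta}))$. We also show that $\gamma_3$ is strictly larger than the dimension of the cut points.
\end{abstract}

\tableofcontents

\section{Introduction}

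We find the precise asymptotics of the length of a shortest path in the range of three-dimensional Brownian motion and simple random walk. The limit is a conformally covariant metric that can be read off from the range alone.

Graph distance on a random walk trace was studied by Burdzy and Lawler~\cite{BL}. Its continuum counterpart, the least dimension of a curve in a Brownian range, was introduced by Burdzy~\cite{Bu}. In dimension three, Lawler~\cite{L1} bounded this dimension from below by that of the cut points, and Fargason~\cite{F} showed that it is less than two.

The closest earlier work is that of Shiraishi~\cite{S}. He proved that the least dimension of a curve between the endpoints is a constant $\gamma_3=2\theta$, where $\theta$ is the growth exponent of distances in a discretization of the Brownian path. He also constructed subsequential limits of these distances as pseudometrics. B\"aumler and Hutchcroft~\cite{BH} independently proved the existence of $\theta$ in a general setting. These results determine distances up to a factor $N^{o(1)}$, and they do not cover the lattice walk; see also \cite[Open problem 3]{HLPS}. The simulations of Shi, Li and Deng~\cite{SLD} point to a pure power law with a power correction, and to $\gamma_3\approx1.480$. Precise asymptotics are known in dimensions four and higher~\cite{Cr,SW}.

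Let $W$ be standard Brownian motion in $\R^3$ started at the origin, and let $K=W([0,1])$. For a compact set $E$ and $x,y\in E$, put
\[
\cN_\eps(x,y;E)=\min\left\{k:\begin{array}{l}\text{some curve in $E$ from $x$ to $y$ is a concatenation}\\ \text{of $k$ curves of diameter at most $\eps$}\end{array}\right\}.
\]
Such counts were used for a single curve by Aizenman and Burchard~\cite{AB}.

We also consider two graphs. As in \cite{S}, the vertices of $G_N$ are the intervals $[k/N,(k+1)/N]\subset[0,1]$, and two of them are adjacent when their Brownian ranges meet. We write $d_N(s,t)$ for the distance in $G_N$ between intervals containing $s$ and $t$. For simple random walk $S$ on $\Z^3$, we write $d_N^{\rm RW}(s,t)$ for the distance between $S_{\lfloor Ns\rfloor}$ and $S_{\lfloor Nt\rfloor}$ in the graph of the edges traversed in the first $N$ steps. By \cite[Theorem 1.1]{S}, $\E\, d_N(0,1)=N^{\theta+o(1)}$.

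\subsection{Main result}

The main theorem shows that the three notions of length obey exact power laws with a common limit.

\begin{theorem}\label{thm:main}
There are constants $\delta,c_{\rm B},c_{\rm S}\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item Almost surely, there is a geodesic metric $D$ on $K$, inducing the Euclidean topology, such that
\[
\sup_{x,y\in K}\bigl|\eps^{\gamma_3}\cN_\eps(x,y;K)-D(x,y)\bigr|=O(\eps^\delta)\qquad(\eps\downarrow0).
\]
\item Almost surely,
\[
\sup_{s,t\in[0,1]}\bigl|N^{-\theta}d_N(s,t)-c_{\rm B}D(W_s,W_t)\bigr|=O(N^{-\delta})\qquad(N\to\infty).
\]
\item For every large $N$, one can couple $S$ and $W$ so that, with probability at least $1-N^{-\delta}$, for all $s,t\in[0,1]$,
\[
\bigl|\sqrt{3/N}\,S_{\lfloor Nt\rfloor}-W_t\bigr|+\bigl|N^{-\theta}d_N^{\rm RW}(s,t)-c_{\rm S}D(W_s,W_t)\bigr|\le N^{-\delta}.
\]
\item For every $p>0$, the moment $m_p=\E[D(W_0,W_1)^p]$ is positive and finite, and for some $\delta_p>0$,
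\[
\E\bigl[d_N^{\rm RW}(0,1)^p\bigr]=m_p\,c_{\rm S}^p\,N^{p\theta}\bigl(1+O(N^{-\delta_p})\bigr).
\]
The same holds for $d_N$, with $c_{\rm B}$ in place of $c_{\rm S}$.
\end{enumerate}
\end{theorem}

In particular, the subsequential limits in \cite{S} are multiples of $D$, and no slowly varying factor appears in their normalization. The theorem does not determine the value of $\gamma_3$.

\subsection{Further results}

Because the limit in part (i) is taken over all real $\eps$ with an exact power, it transforms locally under maps that are infinitesimally similarities. For a M\"obius transformation $\Phi$ of $\R^3\cup\{\infty\}$, let $|\Phi'|$ be its local scale factor.

\begin{theorem}\label{thm:cov}
Almost surely, for every M\"obius transformation $\Phi$ that is finite on $K$ and all $x,y\in K$,
\[
\lim_{\eps\downarrow0}\eps^{\gamma_3}\cN_\eps\bigl(\Phi(x),\Phi(y);\Phi(K)\bigr)=\inf_\pi\int_\pi|\Phi'|^{\gamma_3}\,\mathrm dD .
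\]
The infimum is over curves from $x$ to $y$ in $K$ of finite $D$-length, and the integral is with respect to $D$-length.
\end{theorem}

The exact power law also shows that Lawler's lower bound is not attained. Let $\xi(1,1)$ be the three-dimensional intersection exponent, so that the cut points have dimension $2-\xi(1,1)$.

\begin{theorem}\label{thm:strict}
We have $\gamma_3>2-\xi(1,1)$.
\end{theorem}

\subsection{Proof of the main theorem}

We compare two notions of length, $d$ and $\tilde d$, on one path. Call a time interval a \emph{link} if the rest of the path touches it only near its two ends. Between two cut times of a link, both lengths are determined by the link alone, so their ratio has a median.

The geometric part of the proof shows that links with any prescribed property of positive probability block all curves. More precisely, around every point, at most scales, finitely many such links separate a ball from the complement of a larger ball. We first obtain finite separating sets from the Gaussian free field. We then produce the prescribed links near their points by a local surgery.

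Now take a $d$-geodesic and prescribe that $\tilde d/d$ be at most a suitable median $\lambda$. The part of the geodesic outside the prescribed links is porous at a positive proportion of scales, so its length is polynomially small. This gives $\tilde d\le\lambda d$ up to a polynomial error. Since $\lambda$ is a median, the reverse inequality holds with the same $\lambda$. The same $\lambda$ serves for all path lengths in a fixed ratio, so these constants converge geometrically. Comparing $\cN_\eps$ with $\cN_{\mu\eps}$ then gives the power law.

Several ideas come from earlier work. The interval maxima and the record scales in Section~\ref{sec:compare} are taken from \cite{S}. Comparing two local metrics through annuli at many scales goes back to Gwynne and Miller~\cite{GM}; see also \cite{DFH} for long-range percolation and \cite{MY,DMMY} for planar gaskets. The surgery is in the spirit of Aizenman and Grimmett~\cite{AG}, and the porosity estimate is that of Koskela and Rohde~\cite{KR}.

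\subsection{Organization}

Section~\ref{sec:prelim} collects estimates on Brownian paths. Section~\ref{sec:cuts} constructs finite separating sets, and Section~\ref{sec:links} replaces their points by prescribed links. Section~\ref{sec:compare} proves the comparison of lengths. The three theorems are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:questions} lists open problems.

\section{Preliminary estimates}\label{sec:prelim}

In this section we fix notation, state the known intersection estimates that we use, and prove three elementary lemmas.

\subsection{Notation and intersection estimates}

Constants $c,C\in(0,\infty)$ may change from line to line and may depend on parameters already fixed. We abbreviate $W([s,t])$ to $W[s,t]$. A \emph{window of level $j$} is an interval $[k4^{-j},(k+1)4^{-j}]$ with $k\ge0$ an integer. For $I=[s,t]$, let
\[
w_I(x)=|I|^{-1/2}(W_{s+x|I|}-W_s),\qquad 0\le x\le1.
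\]
A \emph{contact} is a pair of distinct times with the same position, and a time is \emph{simple} if it is in no contact. Fixed times are almost surely simple. A \emph{cut time of $[u,v]$} is a time $t\in(u,v)$ with $W[u,t)\cap W(t,v]=\varnothing$. For an integer $h$, the \emph{walk at resolution $h$} is $X_t=\sqrt3\,2^{-h}S_{4^ht}$, linearly interpolated.

We use the following results of Lawler.

\begin{enumerate}[label=\textup{(L\arabic*)}]
\item Run $k+l$ independent Brownian motions from points of the unit ball until they reach radius $R$. The supremum over starting points of the probability that the first $k$ avoid the other $l$ is $R^{-\xi(k,l)+o(1)}$. We have $\xi(1,2)=\xi(2,1)=1$, and $\xi(k,\cdot)$ is strictly increasing~\cite{L3}. Hence
\[
\zeta:=\xi(1,1)/2<1/2,\qquad \xi(1,3)>1,\qquad\xi(2,2)>1.
\]
\item Two Brownian motions started at distance $r$ and run for time $t\ge r^2$ are disjoint with probability $\asymp(r^2/t)^\zeta$. If $I,I'\subset[1/4,3/4]$ are windows of level $j$ whose indices differ by $k\ge0$, the probability that both have disjoint past and future within $[0,1]$ is at most $C4^{-j\zeta}(k+1)^{-\zeta}$. The cut times of $[0,1]$ have dimension $1-\zeta$. See \cite{L1}.
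\item Let $X$ be Brownian motion or the walk at resolution $h$, and let $2^{-h/4}\le|I|\le1$. Outside an event of probability $C2^{-ch}$, an independent copy of $X$ started anywhere within distance $2^{1-h/4}$ of $X(I)$ meets $X(I)$ within time $2^{-h/3}$ with probability at least $1-C2^{-ch}$. This is the uniform hitting estimate of \cite[Section 2]{L2}.
\end{enumerate}

\subsection{A local coupling}

Fix a small constant $\kappa>0$. Given $h$, put $n=\lfloor\kappa h\rfloor$ and call the windows of level $5n$ \emph{blocks}. The next lemma couples the walk with $W$ without losing independence between blocks.

\begin{lemma}\label{lem:coupling}
If $\kappa$ is small enough, the walk $X$ at resolution $h$ can be coupled with $W$ so that the pairs of their increment processes on different blocks are i.i.d., and the following holds. For each $T\in[1,4]$, with probability at least $1-C2^{-ch}$, we have $\sup_{[0,5]}|X-W|\le2^{-h/4}$ and
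\begin{equation}\label{eq:contacts}
X(I)\cap X(J)\ne\varnothing\iff W(I)\cap W(J)\ne\varnothing
\end{equation}
whenever each of $I,J$ is a block in $[0,5]$ or the interval $[T-4^{-5n},T]$. Moreover, if such $I,J$ are disjoint and their ranges meet, the walk traverses a common edge during $I$ and $J$.
\end{lemma}

\begin{proof}
Use Skorokhod embedding independently on each block. The error on one block is at most $2^{-h/3}$ with probability $1-C2^{-h}$. Summing over the blocks gives the uniform bound for small $\kappa$.

Let $I$ precede $J$. If the ranges of one process meet, those of the other come within distance $2^{1-h/4}$. Apply (L3) to the latter process at the first time in $J$ at which this happens, and then $h$ more times in succession. With probability $1-C2^{-ch}$ it meets its range on $I$ within time $2^{-h/4}$. For the walk, each meeting is followed by a common edge with probability at least $1/6$, so a common edge also occurs.

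This meeting takes place during $J$ unless the approach was within time $2^{-h/4}$ of the end of $J$. In that case the position at the end of $J$ is, with high probability, within $2^{-h/9}$ of the range on $I$. That event has probability at most $C2^{5n-h/9}$. A union bound over the $C4^{10n}$ pairs completes the proof for small $\kappa$.
\end{proof}

The same proof applies with any fixed time horizon in place of $5$.

\subsection{Radial steps and double points}

Fix $z\in\R^3$ and an integer $m$. Record the successive visits of $W$ to the spheres $\partial B(z,2^{-i})$, $-1\le i\le m$, ignoring repeated visits to the same sphere. The interval from a recorded visit to the sphere of index $i\ge0$ until the next recorded visit is a \emph{step of level $i$}. If $|W_0-z|<1$, the initial interval is also a step, whose level is the largest $i\le m$ with $|W_0-z|<2^{-i}$. The steps of level at least $i$ cover all times at which $|W-z|<2^{-i}$.

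Suppose that $W$ is a Brownian motion in some filtration. Suppose also that each step has a weight, at least one, which is known when the step ends and has a uniformly bounded conditional exponential moment when it begins. Let $U_i$ be the total weight at level $i$.

\begin{lemma}\label{lem:steps}
For $A,\beta>0$ there is $M$ such that, for large $m$, with probability at least $1-e^{-Am}$, all but $\beta m$ levels $i\in[0,m]$ satisfy
\begin{equation}\label{eq:steps}
\sum_{k\ge i}2^{-(k-i)/2}U_k\le M .
\end{equation}
\end{lemma}

\begin{proof}
The recorded indices form a chain that moves inward with probability at most $1/3$, and escapes from index $-1$ with probability $1/2$. So the number $Z$ of steps satisfies $\E e^{cZ}\le C^m$. Together with the exponential moments of the weights, this gives $\sum_kU_k\le C_Am$ with probability $1-e^{-Am}$. The sum over $i$ of the left side of \eqref{eq:steps} is at most $4\sum_kU_k$, and the claim follows.
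\end{proof}

The \emph{arms} of duration $\eta$ of a contact $(s,t)$ are the four sets $W[s-\eta,s)$, $W(s,s+\eta]$, $W[t-\eta,t)$ and $W(t,t+\eta]$.

\begin{lemma}\label{lem:arms}
Almost surely, there is no contact whose arms, for some $\eta>0$, can be divided into two nonempty groups with disjoint unions. In particular, for fixed $u<v$, no cut time of $[u,v]$ is in contact with another time in $[u,v]$.
\end{lemma}

\begin{proof}
It suffices to fix $\eta$ and $c$ and to treat contacts with $\eta<s<t-4\eta<1/\eta$ whose arms of duration $\eta/4$ have diameter at least $c$. Let $I\ni s$ and $J\ni t$ be windows of small length $\delta$. By L\'evy's modulus, we may assume that $W(I)\cup W(J)$ has diameter at most $\delta^{1/2}\log(1/\delta)$.

The four paths of duration $\eta/2$ leaving the endpoints of $I$ and $J$ have independent increments. Given these increments, the displacement from $I$ to $J$ has a bounded density. By (L1), the pair $I,J$ therefore contributes probability at most $\delta^{3/2+\xi/2-o(1)}$, where $\xi=\min\{\xi(1,3),\xi(2,2)\}>1$. There are $C\delta^{-2}$ pairs, so the total tends to zero.
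\end{proof}

\section{Finite cuts}\label{sec:cuts}

In this section we separate the Brownian range by finitely many points. Let $A$ be compact and $A'\supset A$ open. A \emph{finite cut} for $(A,A')$ consists of a finite set $F$ of times and a locally constant colouring of the remaining times as \emph{in} or \emph{out}. We require that times with position in $A$ are in, that times with position outside $A'$ are out, and that no contact joins times of different colours.

\begin{proposition}\label{prop:cuts}
Almost surely, the path $W[0,\infty)$ has a finite cut for every such pair $(A,A')$. One may take $F$ to consist of simple times at which the colour changes.
\end{proposition}

\subsection{A lattice estimate}

We use the following result of Cai and Ding~\cite[Theorem 1.2]{CD}. For the Gaussian free field on the cable graph of $\Z^3$, a sign cluster joins the box of radius $r$ to the boundary of the box of radius $R$ with probability at most $C(r/R)^{1/2}$. By Lupu's coupling~\cite{Lu}, sign clusters are the clusters of the loop soup of intensity $1/2$. Hence the same bound holds for the field with zero boundary values in any larger box. Fix $\eta>0$ so that, for large $R$, a sign cluster joins $B(0,\eta R)$ to $\partial B(0,R)$ with probability at most $1/10$.

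Let $\Lambda=[-mR,mR]^3\cap\Z^3$ with $m\ge4$, and put $b=uR^{-1/2}$. Let $\mathcal X$ be the Poisson process of random walk excursions from $\partial\Lambda$ with intensity $b^2/2$. It is essential below that the probability $1/2$ does not depend on $u$.

\begin{lemma}\label{lem:lattice}
For all $m\ge4$ and $u\ge1$ there is $k$ such that, for large $R$, the following has probability at least $1/2$. The edges can be coloured so that those in $B(0,\eta R)$ are in, those traversed by $\mathcal X$ in $B(0,(m-1)R)\setminus B(0,2R)$ are out, and the trajectories of $\mathcal X$ change colour at most $k$ times in total.
\end{lemma}

\begin{proof}
Subdivide every edge into $q$ edges of conductance $q$, and run $\mathcal X$ on the subdivided graph. Watched at lattice points, it has the original law. We choose $q$ large after $R$. All constants below are independent of $q$ and $R$.

\emph{Step 1: a moment identity.} Add an independent loop soup $\mathcal L$ of intensity $1/2$, killed on $\partial\Lambda$. Let $\mathsf t$ be the total local time of $\mathcal X\cup\mathcal L$. Let $\psi=b+\phi$, where $\phi$ is the free field with zero boundary values.

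For a vertex set $V\supset\partial\Lambda$, a \emph{$V$-excursion} is an unoriented path $e$ with endpoints $e^\pm\in V$ and nonempty interior outside $V$. The weight of an oriented path is the product of its conductances divided by the product of the total conductances at its interior vertices. Let $w(e)$ be half the sum of the weights of the orientations of $e$. Let $N_e$ count the occurrences of $e$ in $\mathcal X\cup\mathcal L$. For $s_e\in[0,1]$ and $\chi\ge0$ supported on $V\setminus\partial\Lambda$,
\begin{equation}\label{eq:iso}
\E\Bigl[\prod_es_e^{N_e}\,e^{-\langle\chi,\mathsf t\rangle}\Bigr]
=\E\exp\Bigl\{-\tfrac12\langle\chi,\psi^2\rangle-\sum_e(1-s_e)w(e)\psi_{e^-}\psi_{e^+}\Bigr\}.
\end{equation}
This is Le Jan's isomorphism with edge weights~\cite{LJ}, applied to the trace of the network on $V$, in which each $e$ is a separate edge. Indeed, both sides equal the same ratio of Gaussian integrals: the loops give the determinant, and $\mathcal X$ gives the boundary term.

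In particular, $\sqrt{2\mathsf t}$ has the law of $|\psi|$, and we denote it by $|\psi|$, with value $b$ on $\partial\Lambda$. Differentiate \eqref{eq:iso} once in each of $s_{e_1},\dots,s_{e_l}$ at $s=1$, for distinct $e_i$. This gives
\begin{equation}\label{eq:moments}
\E\Bigl[\prod_iN_{e_i}\Bigm|\mathsf t|_V\Bigr]\le\prod_iw(e_i)\,|\psi_{e_i^-}|\,|\psi_{e_i^+}|.
\end{equation}

\emph{Step 2: the choice of $V$.} Let $V$ consist of $\partial\Lambda$, the vertices in $B(0,\eta R)$, the components of $\{|\psi|>2b\}$ that meet this ball, and the neighbours of these components. The event $\{V=V_0\}$ is determined by $\mathsf t|_{V_0}$, and $|\psi|\le2b$ at the endpoints of every $V$-excursion. Thus, given $V$, the expectation in \eqref{eq:moments} is at most $\prod_i4b^2w(e_i)$.

Since $|\psi|>2b$ implies $|\phi|>b$, and the cable field is continuous, for large $q$ we have $V\setminus\partial\Lambda\subset B(0,R+1)$ with probability at least $4/5$.

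\emph{Step 3: clusters of excursions.} Condition on $V$, and consider only $V$-excursions of diameter at least one. For $r=1,2,4,\dots$, tile space by cubes $Q$ of side $r$. Write $\capa$ for capacity in the cable graph of $\Z^3$. The weight of the excursions from a set to a given distance is at most the corresponding effective conductance. Hence
\begin{equation}\label{eq:mass}
w\{e:e\text{ has an endpoint in }Q,\ \diam e\ge r/3\}\le C\capa(V\cap Q)\le Cr .
\end{equation}
For a path $e$, put
\[
Z_r(e)=r^{-1}\sum_{Q:\dist(Q,e)\le2r}\capa(V\cap Q).
\]
A walk that comes within distance $2r$ of $Q$ then hits $V$ within distance $Cr$ of $Q$ with probability at least $c\capa(V\cap Q)/r$. Summing over $Q$ shows that $\E Z_r\le C$ for a walk stopped on $V$, from any starting point. The increments of $Z_r$ are bounded, so the Markov property gives $\Pp(Z_r>t)\le Ce^{-ct}$.

An excursion of diameter at least $r$ is covered by two parts: the part after its diameter first reaches $r/3$, and the analogous part of its reversal. Each is a walk stopped on $V$. By \eqref{eq:mass},
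\[
w\{e:\diam e\ge r,\ Z_r(e)>2t\}\le CR^3r^{-2}e^{-ct}.
\]
Excursions of diameter less than $r$ have $Z_r\le C$. For small $\delta>0$, call $e$ \emph{tame} if $Z_r(e)\le(R/r)^{1/2}$ for all $r\le\delta R$. The expected number of excursions that occur and are not tame is at most
\[
Cu^2\sum_{r\le\delta R}(R/r)^2e^{-c(R/r)^{1/2}}.
\]
For tame $e$, \eqref{eq:mass} gives
\[
4b^2\,w\{e':e'\text{ meets }e,\ \diam e'<\delta R\}\le Cb^2\sum_{r\le\delta R}rZ_r(e)\le Cu^2\delta^{1/2}.
\]
Choose $\delta<1/2$ so that the first bound is at most $1/10$ and the second at most $1/2$.

Among the excursions that occur, let $\mathcal K$ be the smallest family that contains those of diameter at least $\delta R$ and is closed under intersection outside $V$. If all excursions that occur are tame, each member of $\mathcal K$ ends a chain of distinct intersecting tame excursions in which only the first has diameter at least $\delta R$. By Step 2 and \eqref{eq:mass}, the expected number of such chains, counted with multiplicity, is at most $Cu^2\delta^{-2}\sum_l2^{-l}$. Markov's inequality gives $k$ such that, with probability at least $1/2$, the inclusion in Step 2 holds and $\sum_{e\in\mathcal K}N_e\le k/2$.

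\emph{Step 4: the colouring.} Colour a lattice edge out if it contains no point of $V$ and is traversed by a member of $\mathcal K$. Colour all other edges in. The first two requirements then hold.

Suppose a trajectory traverses two consecutive edges without visiting $V$, and one of them is out. Then the excursion containing both belongs to $\mathcal K$, so both are out. Every change of colour therefore occurs at one of the two ends of an occurrence of a member of $\mathcal K$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Proposition~\ref{prop:cuts}]
Fix $m$. The trajectories of $\mathcal X$ that hit $B(0,R)$ are independent and Poisson in number, with mean at least $cu^2$. From the hitting time, each is a simple random walk. Stop it on leaving $B(0,(m-1)R)$. Let $p_{R,k}$ be the probability that a single such walk admits a colouring as in Lemma~\ref{lem:lattice} with at most $k$ changes. The lemma gives
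\[
\tfrac12\le\exp\{-cu^2(1-p_{R,k})\},\qquad\text{so}\qquad p_{R,k}\ge1-Cu^{-2}.
\]

Take a sequence of powers of two $R$ along which the rescaled starting laws converge to a law $\nu$. By Lemma~\ref{lem:coupling} we may couple the walks with one Brownian motion started from $\nu$, so that the rescaled walks converge almost surely. We may also arrange that disjoint time intervals whose Brownian ranges meet eventually share a lattice edge, after an arbitrarily small enlargement.

With probability at least $1-Cu^{-2}$, infinitely many of the walks admit a colouring. Along a subsequence, their at most $k$ times of colour change converge to a set $F$. The limiting colouring has no contact between different colours outside $F$, since such a contact would give a common edge of two colours. Let $u\to\infty$. We conclude that, almost surely, Brownian motion started from $\nu$ and stopped on leaving $B(0,m-1)$ has a finite cut for $(\overline B(0,\eta/2),B(0,3))$.

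By the Markov property at time one, the same holds from almost every starting point in $B(0,m-1)$. Let $m\to\infty$ and use transience, scaling and translation. Almost surely, $W[0,\infty)$ then has a finite cut for $(\overline B(z,\eta r/2),B(z,3r))$, for all $(z,r)$ in a countable dense set. Given $(A,A')$, cover $A$ by finitely many of the inner balls whose outer balls lie in $A'$. Colour a time in if it is in for one of these balls. This is a finite cut.

Finally, by Lemma~\ref{lem:arms}, the four arms of any contact have the same colour when they are short enough. So times of colour change are simple, and the other times of $F$ may be given the surrounding colour.
\end{proof}

\section{Links and barriers}\label{sec:links}

In this section we replace the points of a finite cut by time intervals with a prescribed property. The estimates depend on that property only through a lower bound on its probability.

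Fix $\rho\in(0,1/4]$ and $p>0$. The \emph{ends} of $I=[s,t]$ are $[s,s+\rho|I|]$ and $[t-\rho|I|,t]$, and the rest of $I$ is its \emph{middle}. We call $I$ a \emph{link of $[u,v]$} if
\[
W[u,s]\cap W[s+\rho|I|,v]=\varnothing,\qquad W[u,t-\rho|I|]\cap W[t,v]=\varnothing .
\]
A \emph{selection rule} is a Borel function $g:C([0,1],\R^3)\to[0,1]$ with $\E g(W)\ge p$. Given $W$, an interval $I$ is \emph{selected} with probability $g(w_I)$, independently for intervals with disjoint interiors. The rule may depend on the length of $I$.

\subsection{Moment estimates}

\begin{lemma}\label{lem:links}
There is $c=c(p,\rho)>0$ such that the following hold for every selection rule.
\begin{enumerate}
\item Each interval $I\subset[1/4,3/4]$ is a selected link of $[0,4]$ with probability at least $c|I|^\zeta$.
\item For $j\ge1/c$, with probability at least $c$, two windows of level $j$ in $[1/4,3/4]$, at distance at least $c$, are selected links of $[0,1]$.
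\end{enumerate}
\end{lemma}

\begin{proof}
Fix a unit vector $e$. Lines are polar, so there is $\eta>0$ such that, with probability at least $1-p/2$, the path $w=w_I$ satisfies
\begin{equation}\label{eq:regular}
\|w\|_\infty\le1/\eta,\qquad\dist(w[\rho,1],\R e)\ge\eta,\qquad\dist\bigl(w[0,1-\rho],w(1)+\R e\bigr)\ge\eta .
\end{equation}
Condition on such a $w$ and rescale so that $I$ has length one. The past and future then have durations at most $t=4/|I|$.

Let $\mathcal T^-$ and $\mathcal T^+$ be the $\eta/3$-neighbourhoods of the segments $[0,-le]$ and $w(1)+[0,le]$. With probability $c(l)>0$, the reversed past and the future stay in $\mathcal T^-$ and $\mathcal T^+$ for unit time and end near the far ends. It then suffices that their continuations avoid each other, the ball $\overline B(0,1/\eta)$, and the opposite tube.

By (L2), they avoid each other for time $t$ with probability at least $c(l^2/t)^\zeta$. Each hits its forbidden set with probability at most $C/\log l$. Restart (L2) at such a hit before time $t/2$, and bound the probability of a later hit by $Cl/\sqrt t$. The probability to be subtracted is thus at most
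\[
C(\log l)^{-1}(l^2/t)^\zeta+Cl\,t^{-1/2}.
\]
Since $\zeta<1/2$, fixing $l$ large proves (i) for large $t$. For bounded $t$, keep both paths in their tubes throughout.

Let $Z$ count the selected links in (ii). By (i) and (L2), $\E Z\ge c4^{j(1-\zeta)}$ and $\E Z^2\le C4^{2j(1-\zeta)}$. The expected number of pairs at distance at most $\beta$ is at most $C(\beta+4^{-j})^{1-\zeta}4^{2j(1-\zeta)}$. Part (ii) follows from the Paley--Zygmund and Markov inequalities, with $\beta$ small.
\end{proof}

\subsection{Links near a cut time}

Fix $u<v$. Let $B_k(x)$ be the closed ball of radius $4^{-k}$ centred at a nearest point of $4^{-k-1}\Z^3$ to $x$. We call these \emph{grid balls}.

Suppose that a ball $B$ of radius $r$ meets $W[u,v]$ and contains neither $W_u$ nor $W_v$. Let $\sigma$ and $\tau$ be the first and last visits to $B$ in $[u,v]$. Given $\sigma$, $\tau$ and the path on $[u,\sigma]\cup[\tau,v]$, the path on $[\sigma,\tau]$ is a Brownian bridge. We call $B$ \emph{$M$-good} if the following hold.
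\begin{enumerate}[label=(\alph*)]
\item $W[u,\sigma]\cap W[\tau,v]=\varnothing$.
\item $\tau-\sigma\ge r^2/M$, $\dist(W_\sigma,W[\tau,v])\ge r/M$ and $\dist(W_\tau,W[u,\sigma])\ge r/M$.
\item Some interval $J_B\supset[\sigma,\tau]$ has $|J_B|\le Mr^2$ and $W(J_B)\subset MB$, and $W([u,v]\setminus J_B)$ avoids $2B\cup W[\sigma,\tau]$.
\end{enumerate}

\begin{lemma}\label{lem:good}
There is $M$ such that, almost surely, for every cut time $t$ of $[u,v]$, infinitely many of the balls $B_k(W_t)$ are $M$-good.
\end{lemma}

\begin{proof}
Condition (a) holds for all large $k$, by Lemma~\ref{lem:arms}.

\emph{Step 1: scales without returns.} Let $m$ be a large power of four. Cover $[u,v]$ by intervals $I$ of length $l^{-2}m^{-2l}$, and let $z$ be the position at the left endpoint of $I$. For large $l$, L\'evy's modulus gives $W(I)\subset B(z,m^{-l}/2)$ for all $I$.

Let $W^1$ and $W^2$ be the paths leaving $I$ backward and forward. Continue them independently outside $[u,v]$, and stop them at distance one from $z$. Decompose each into moves between consecutive spheres $\partial B(z,m^{-i})$. Call $i<l$ \emph{split} if one path makes an inward move between radii $m^{-i}$ and $m^{-i-1}$, and the first outward move of the other path between these radii avoids the first inward move and the first two outward moves of the former.

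A move is inward with probability $1/(m+1)$. So the two paths make at least $k$ inward moves in total with probability at most $C^l(C/m)^k$.

Given all their endpoints, the moves are independent. Consider an outward move, or the reversal of an inward move, from its first visit to radius $2m^{-i-1}$ until it reaches radius $m^{-i}/2$. It is an $h$-transform of Brownian motion by a Poisson kernel or a Green function of a shell. By Harnack's inequality, its density with respect to free Brownian motion is bounded. By (L1), each split level therefore costs a further factor $m^{-\xi(1,3)+o(1)}$. The probability of at least $(1-2\beta)l$ split levels is at most
\[
C^l\,m^{-(1-2\beta)(1+\xi(1,3)-o(1))l},
\]
where $o(1)\to0$ as $m\to\infty$. There are $Cl^2m^{2l}$ intervals and $\xi(1,3)>1$. So we can fix $\beta>0$ and $m$ such that, almost surely for large $l$, no interval has this many split levels.

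Now let $I$ contain a cut time $t$. Call $i$ \emph{clean} if, between its first and last visits to $\overline B(z,m^{-i-1})$ in $[u,v]$, the path stays in $B(z,m^{-i})$. The point $W_t$ is visited only once in $[u,v]$. Hence every level $i$ beyond a threshold independent of $l$ is clean or split. For large $l$, at least $\beta l$ levels are therefore clean. At least $\beta l/4$ pairs of successive clean levels $i<i'$ then satisfy $i'-i\le2/\beta$.

\emph{Step 2: durations.} For such a pair, take $B=B_k(W_t)$ with $4^{-k}=m^{-i'-1}/4$. Let $J_B$ be the interval between the first and last visits to $\overline B(z,m^{-i-1})$. Then $2B\cup W[\sigma,\tau]$ lies in that ball, and $W(J_B)\subset B(z,m^{-i})$.

Apply Lemma~\ref{lem:steps} down to radius $m^{-l}$. Give a step of level $a$ and duration $\Delta$ the weight $1+4^a\Delta+4^{-a}/\Delta$, omitting the last term for the initial step. Take a union bound over centres in $m^{-l}\Z^3\cap B(0,l)$. For large $M$, it follows that all but an arbitrarily small proportion of our pairs satisfy $|J_B|\le Mr^2$ and $\tau-\sigma\ge r^2/M$. Indeed, $|J_B|$ is at most the time spent in $B(z,m^{-i})$, and $[\sigma,\tau]$ contains a step of level $2k+3$. Thus a positive proportion of the indices $k$ satisfy (c) and have $\tau-\sigma\in[r^2/M,Mr^2]$.

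\emph{Step 3: separation.} Condition on the path before and after the bridge of $B_k(x)$, and suppose that its duration lies in $[r^2/M,Mr^2]$. The conditional probability that $B_{k+1}(x)$ is visited and violates (b) with constant $M'$ tends to zero as $M'\to\infty$. For a given bridge this holds because it almost surely enters the interior of that ball and never returns to its entrance point, and likewise for its reversal. The convergence is uniform because the rescaled endpoints and duration range over a compact set, and the quantities in (b) are almost surely continuous in these parameters.

This violation is determined by the path before and after the bridge of $B_{k+1}(x)$. So these conditional probabilities multiply along a nested sequence of grid balls. There are at most $C^k$ such sequences of length $k$ in a bounded region. For large $M'$, the Borel--Cantelli lemma shows that violations occur for an arbitrarily small proportion of indices, for all $x$ simultaneously. Since $B_{k+1}(W_t)$ inherits (c) from $B_k(W_t)$ with a larger constant, the lemma follows.
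\end{proof}

\begin{proposition}\label{prop:near}
Let $J\subset[u,v]$ be an open interval. As $j\to\infty$, uniformly over selection rules,
\[
\Pp\bigl(J\text{ contains a cut time of }[u,v]\text{ but no selected link of }[u,v]\text{ of level }j\bigr)\to0.
\]
\end{proposition}

\begin{proof}
Let $\mathcal Z$ be the set of selected links of $[u,v]$ of level $j$ in $J$. Fix $k_0$, and let $j$ be large in terms of $k_0$. For a grid ball $B$ of radius $r\in[4^{-k_0},1]$, let $A_B$ be the event that $\mathcal Z=\varnothing$ and $B$ is $M$-good with $J_B\subset J$.

Resample the bridge on $[\sigma,\tau]$ and the selection of the windows that meet it. This preserves the joint law. We claim that on $A_B$, with conditional probability at least $c$, the new bridge stays in $2B$ and contains two selected links of $[u,v]$ of level $j$, with ranges in $B$, at time distance at least $cr^2$.

To see this, choose a window $I'$ near the midpoint of $[\sigma,\tau]$, whose length is a small fixed multiple of $r^2$. Ask that $W(I')$ lie near the centre of $B$ and that $w_{I'}$ satisfy \eqref{eq:regular} with $\rho=1/4$. Ask also that $I'$ contain two links of $I'$ as in Lemma~\ref{lem:links}(ii). The law of the bridge on $I'$ is bounded below, on bounded sets of paths, by a multiple of Wiener measure. So this has probability at least $c$.

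Next ask that the bridge reach the start of $W(I')$, and leave its end, through two disjoint thin tubes. Near $W(I')$ the tubes follow the two rays in \eqref{eq:regular}, and otherwise they avoid $W(I')$. They lie in the interior of $B$, except within distance $r/(2M)$ of $W_\sigma$ and $W_\tau$, respectively. By (b) and (c), this again has probability at least $c$. By (a) and (b), $I'$ is now a link of $[u,v]$ with $\rho=1/4$. The two links in its middle half are then links of $[u,v]$, which proves the claim.

By (c), every contact created or destroyed by this resampling has both times in $J_B$. So windows disjoint from $J_B$ keep their status, and every member of the new set $\mathcal Z$ meets $J_B$. The new configuration therefore lies in the event $S_B$ that
\begin{itemize}
\item the union of the windows in $\mathcal Z$ has diameter in $[cr^2,(M+2)r^2]$, and
\item all their ranges meet $MB$, and one of them is contained in $B$.
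\end{itemize}
A configuration belongs to boundedly many of the events $S_B$, since the first condition determines $r$ and the second the centre, up to boundedly many choices. Hence
\[
\sum_B\Pp(A_B)\le C\sum_B\Pp(S_B)\le C,
\]
with $C$ independent of $k_0$, $j$ and the rule.

Thus the event that $\mathcal Z=\varnothing$ and at least $l$ of these balls are $M$-good with $J_B\subset J$ has probability at most $C/l$. If $J$ contains a cut time, the number of such balls tends to infinity with $k_0$, by Lemma~\ref{lem:good}. Let $j$, $k_0$ and $l$ tend to infinity, in this order.
\end{proof}

\subsection{Barriers at many scales}

A \emph{barrier of level $j$} for $B(z,r)$ is a finite set of selected windows of level $j$, with ranges in the annulus $\{r<|x-z|<2r\}$, together with a locally constant colouring of all times outside their middles. We require the following.
\begin{enumerate}
\item Times with $|W-z|\le r$ are in, and times with $|W-z|\ge2r$ are out.
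\item The two ends of each window have different colours.
\item The two times of any contact either lie in the same window or have the same colour.
\end{enumerate}

\begin{corollary}\label{cor:barrier}
For a fixed ball and starting point, a barrier of level $j$ exists with probability tending to one as $j\to\infty$, uniformly over selection rules.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:cuts}, there is a finite cut whose points lie in the open annulus. Each $t\in F$ is a cut time of a small rational interval $[u,v]$. Since $t$ is simple, it has a rational neighbourhood $J\subset[u,v]$ whose times have contacts only within $[u,v]$. Proposition~\ref{prop:near} gives, with probability tending to one, a selected link of $[u,v]$ in each such $J$. Within $[u,v]$, move the change of colour from $t$ to this link.
\end{proof}

The next proposition provides barriers at most scales with a failure probability small enough for a union bound over centres.

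\begin{proposition}\label{prop:many}
For $A,\beta>0$ there is an integer $d_0$ with the following property. Let $\mathcal J$ be a set of levels, each with a selection rule, and let $z\in\R^3$. For large $m$, with probability at least $1-e^{-Am}$, all but $\beta m$ indices $i\in[0,m]$ with $i+d_0\in\mathcal J$ admit a barrier of level $i+d_0$ for $B(z,2^{-i})$.
\end{proposition}

\begin{proof}
Let $r=2^{-i}$. A \emph{passage} at index $i$ starts when $W$ hits $\{r\le|x-z|\le2r\}$ and ends when it leaves $\{r/2<|x-z|<4r\}$. We record it together with its starting time modulo $r^2$. The conditional probability, given $W$, that there is no barrier at index $i$ is a function $f_i$ of the list of these passages.

Consider indices at least four apart, omitting those whose larger annulus contains $W_0$. The corresponding annuli are disjoint, and so are the windows that their barriers may use. Hence the conditional probability that a set $\mathcal I$ of them all fail is $\prod_{i\in\mathcal I}f_i$.

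The law of the next passage at index $i$, as a function of the present position and time, solves the backward heat equation and is periodic in time. By the parabolic Harnack inequality, these laws are all comparable on $\partial B(z,3r)$, and likewise on $\partial B(z,3r/4)$. Introduce a reference Brownian motion for each index, started at time zero at $z$ or at a fixed point of $\partial B(z,4r)$, on the same side as $W_0$. Given the past, the law of each passage of $W$ is then at most $C$ times the corresponding law for the reference motion.

Consecutive passages belong to equal or neighbouring indices of $\mathcal I$. Summing over their possible orders, we find that all indices in $\mathcal I$ fail, with at most $M$ passages each, with probability at most
\[
|\mathcal I|\,\bigl(C^M\eps(d_0)\bigr)^{|\mathcal I|}.
\]
Here $\eps(d_0)$ bounds the failure probability for the reference motion. By scaling and Corollary~\ref{cor:barrier}, it tends to zero as $d_0\to\infty$.

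By Lemma~\ref{lem:steps} with unit weights, we can choose $M$ so that, with probability $1-e^{-2Am}$, at most $\beta m/2$ indices have more than $M$ passages. If more than $\beta m$ indices fail, there is then a set $\mathcal I$ as above with $|\mathcal I|\ge\beta m/10$. Sum over the at most $2^{m+1}$ such sets and take $d_0$ large.
\end{proof}

\section{Comparison of lengths}\label{sec:compare}

In this section we show that any two of our notions of length are proportional up to a polynomial error.

\subsection{Three length schemes}

Fix a resolution $h$, and call the windows of level $h$ \emph{cells}. A \emph{scheme} specifies a path $X$ and, for each interval $I$, a class of curves called \emph{pieces}.
\begin{itemize}
\item[(E$_\mu$)] For $\mu\in[1,2]$, take $X=W$. A piece is a curve in $W(I)$ of diameter at most $\mu2^{-h}$.
\item[(B)] Take $X=W$. A piece is a curve in $X(I\cap J)$ for some cell $J$.
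\item[(S)] Take the walk $X$ of Lemma~\ref{lem:coupling}, and define pieces as in (B).
\end{itemize}
Let $d^I(s,t)$ be the least number of pieces forming a curve from $X_s$ to $X_t$. After rescaling, these are $\cN_\eps$, $d_N$ and $d_N^{\rm RW}$, the last two up to a bounded additive error. They are universally measurable, since their sublevel sets are projections of Borel sets. All constants below are uniform in $\mu$.

Following \cite{S}, put
\[
Y_I=\sup_{[u,v]\subset I}d^{[u,v]}(u,v),\qquad\alpha_h=\E Y_{[0,1]},\qquad a_j=\alpha_{h-j}.
\]
Then $Y$ is monotone and subadditive, $d^I(s,t)\le Y_{[s,t]}$, and $a_j$ is the mean of $Y$ for a window of level $j$. We have
\begin{equation}\label{eq:tail}
\Pp(Y_{[0,1]}>x\alpha_h)\le Ce^{-cx}.
\end{equation}
The proof is that of \cite[Proposition 2.2]{S}. Restart each time $Y$ exceeds $2\alpha_h$, using real times for (E$_\mu$) and cell endpoints otherwise. Each restart occurs before time one with conditional probability at most $1/2$ and adds at most $2\alpha_h+1$.

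Let $\chi_\rho(I)$ be the $d^I$-distance between the two ends of $I$. Suppose that $I$ is a link of $[u,v]$, that its ends and middle are unions of blocks, and that \eqref{eq:contacts} holds. Points visited by $X$ in the middle of $I$ are then visited at no time of $[u,v]\setminus I$. So a curve in $X[u,v]$ from before $I$ to after $I$ uses at least $\chi_\rho(I)$ pieces in crossing this link. The crossings of different links are disjoint.

\begin{lemma}\label{lem:regular}
For $l\le h$,
\begin{equation}\label{eq:regularity}
c\,2^{(h-l)/2}\alpha_l\le\alpha_h\le4^{h-l}\alpha_l .
\end{equation}
For large $h$, with probability at least $c$, the $d^{[0,4]}$-distance between $[0,1/4]$ and $[3/4,4]$ is at least $c\alpha_h$.
\end{lemma}

\begin{proof}
The upper bound is subadditivity. Suppose that $k$ is large and
\begin{equation}\label{eq:record}
\alpha_l\le C_02^{-(k-l)/2}\alpha_k\qquad(l\le k).
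\end{equation}
At resolution $k$, $Y_{[0,1]}$ is at most the maximum of $d^{[u,v]}(u,v)$ over $u,v\in4^{-m}\Z$, plus twice the maximum of $Y$ over windows of level $m$. By \eqref{eq:tail} and \eqref{eq:record}, the latter maximum has mean at most $CC_0m2^{-m/2}\alpha_k$.

Fix $m$ large. Then some such interval $[u,v]$ has $\E d^{[u,v]}(u,v)\ge c\alpha_k$. By the Paley--Zygmund inequality and \eqref{eq:record}, there are $p>0$ and a power of two $\rho$, depending only on $C_0$, with
\[
\Pp\bigl(\chi_\rho([u,v])\ge c\alpha_k\bigr)\ge p.
\]

Fix $j\ge1$ and pass to resolution $k+j$. Place consecutive intervals of length $4^{-j}(v-u)$ in $[1/4,3/4]$, and select those with $\chi_\rho\ge c\alpha_k$. By the independence in Lemma~\ref{lem:coupling}, this is a selection rule. Lemma~\ref{lem:links}(i) gives at least $c4^{j(1-\zeta)}$ selected links on average. Hence, for $k$ large in terms of $j$, the $d^{[0,4]}$-distance between $[0,1/4]$ and $[3/4,4]$ has mean at least $c(C_0)4^{j(1-\zeta)}\alpha_k$. This distance is at most $Y_{[0,1]}$.

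Call $k$ a record if \eqref{eq:record} holds with $C_0=1$. Pieces have diameter at most $Ck2^{-k}$ with high probability, so $\alpha_k\ge c2^k/k$, and there are infinitely many records. Since $\zeta<1/2$, we can fix $j$ such that $\alpha_{k+j}>2^{j/2}\alpha_k$ for every large record $k$. So the gaps between records are bounded, and monotonicity gives \eqref{eq:regularity}. Uniformity in $\mu$ follows by scaling.

Now \eqref{eq:record} holds for all $k$ with a fixed $C_0$. Take $j=1$ and use \eqref{eq:tail} and the Paley--Zygmund inequality to obtain the last assertion.
\end{proof}

\subsection{Standard windows}

Fix two schemes, not both (S), and mark the quantities of the second with a tilde. By (L2), there are dyadic numbers $0<t_1<t_2<t_3<t_4<1$ such that, with positive probability, $[0,1]$ has a cut time in each interval $(t_i,t_{i+1})$. From now on, links and barriers are defined with a fixed power of two $\rho<\frac12\min\{t_1,1-t_4\}$.

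For a window $I$ whose rescaled path has this property, let $\sigma_I$ and $\tau_I$ be its first and last cut times in the part corresponding to $[t_1,t_4]$. The \emph{terminals} of $I$ are the two blocks containing these times. The \emph{core} $C_I$ is the interval from one terminal to the other, both included. Put
\[
\ell_I=d^{C_I}(\sigma_I,\tau_I),\qquad\tilde\ell_I=\tilde d^{C_I}(\sigma_I,\tau_I).
\]
A window of level $j$ is \emph{standard} if these quantities are defined and
\[
c_0\le\ell_I/a_j\le1/c_0,\qquad c_0\le\tilde\ell_I/\tilde a_j\le1/c_0,\qquad|W_{\sigma_I}-W_{\tau_I}|\ge c_02^{-j}.
\]

\begin{lemma}\label{lem:standard}
There are $c_0,p>0$ such that, for large $h$, each window of level $j\le4n$ is standard with probability at least $2p$.
\end{lemma}

\begin{proof}
Only the lower bounds on $\ell_I$ and $\tilde\ell_I$ need an argument. Select the subwindows $I'$ of level $j+j'$ with $\chi_{1/4}(I')\ge ca_{j+j'}$. By Lemma~\ref{lem:regular}, this has probability at least $c$.

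Fix $j'$ large and apply Proposition~\ref{prop:near} inside $I$, with ends of relative length $1/4$. Except with arbitrarily small probability, a cut time in the part $(t_2,t_3)$ is accompanied by a selected link of $I$ in that part. This link forces $\ell_I\ge c4^{-j'}a_j$. The same argument applies to $\tilde\ell_I$.
\end{proof}

Fix $T\in[1,4]$, a multiple of $4^{-h}$ unless both schemes are of type (E), and write $d=d^{[0,T]}$ and $\tilde d=\tilde d^{[0,T]}$. Fix $A>0$. We say that an event is \emph{likely} if its complement has probability at most $C2^{-Ah}$, plus $C2^{-ch}$ when (S) is one of the schemes. By Lemma~\ref{lem:coupling}, \eqref{eq:tail} and transience, it is likely that all of the following hold on the time interval $[0,5]$.
\begin{itemize}
\item The conclusions of Lemma~\ref{lem:coupling} hold when (S) is used, and the paths stay in $B(0,h)$.
\item Windows of level $j\in\{0,3n,5n\}$ have $Y\le h^2a_j$ and $\tilde Y\le h^2\tilde a_j$.
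\item The Brownian range of each block has diameter at most $h2^{-5n}$.
\item Each ball of radius $2^{1-3n}$ meets the Brownian ranges of at most $h^2$ windows of level $3n$.
\end{itemize}
We work on this event. A \emph{traversal} of a core is a curve from the $X$-range of one terminal to that of the other, whose interior points are visited only during the core. A traversal consists of at least $\ell_I-2h^2a_{5n}$ pieces or parts of pieces.

\begin{lemma}\label{lem:traversal}
Suppose that $B(z,r)$, with $r\ge2^{-4n}$, has a barrier of standard windows of level $j\le4n$, none containing $T$ in its interior. Then every curve in $X[0,T]$ from $B(z,r/2)$ to the complement of $B(z,3r)$ contains a traversal of one of their cores.
\end{lemma}

\begin{proof}
In each window, give the blocks up to and including the first terminal the colour of the left end. Give those from the last terminal onward the colour of the right end. The remaining blocks of the window are \emph{inner}.

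No contact within the window jumps over $\sigma_I$ or $\tau_I$, and the two terminals have disjoint ranges. So blocks of different colours have disjoint ranges, and an inner block meets only blocks of its own core. By \eqref{eq:contacts}, the same is true for $X$. The curve joins the union of the in-ranges to the union of the out-ranges. A minimal subcurve doing so is a traversal.
\end{proof}

\subsection{A rough comparison}

We will need a bound that loses a small power but applies to every part of a geodesic.

\begin{lemma}\label{lem:rough}
For every $\eta>0$, it is likely that
\begin{equation}\label{eq:rough}
\tilde d(s,t)\le2^{\eta n}\,\tilde a_{3n}\Bigl(1+\frac{d(s,t)}{a_{3n}}\Bigr)\qquad(s,t\in[0,T]).
\end{equation}
Moreover, $\tilde\alpha_h/\alpha_h=2^{o(h)}$.
\end{lemma}

\begin{proof}
We may assume $\eta<1$. Apply Proposition~\ref{prop:many} to standard windows, with a union bound over centres in $2^{-5n}\Z^3\cap B(0,h)$. It is likely that each centre has a barrier at some index $i\in[3n+3,3n+\eta n/4]$ whose annulus does not contain $W_T$. By Lemma~\ref{lem:traversal} and \eqref{eq:regularity}, every curve of diameter at least $2^{-3n}$ then uses at least $c2^{-\eta n/2}a_{3n}$ pieces.

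Cut a $d$-geodesic each time it has moved distance $2^{-3n}$. This gives at most $1+C2^{\eta n/2}d(s,t)/a_{3n}$ subcurves. Cover $[0,T]$ by windows of level $3n$, merging an incomplete last window with its predecessor. Each subcurve meets the ranges of at most $h^2$ of these intervals, and their intersection graph is connected. By \eqref{eq:contacts}, that graph is the same in the second scheme. So any time labels of the endpoints of the subcurve are at $\tilde d$-distance at most $Ch^4\tilde a_{3n}$. This proves \eqref{eq:rough}.

Put $q_h=\tilde\alpha_h/\alpha_h$. Take $T=1$, $s=0$ and $t=1$ in \eqref{eq:rough}, and use the last assertion of Lemma~\ref{lem:regular}. This gives $q_h\le2^{2\eta n}q_{h-3n}$ for large $h$. By symmetry, $|\log q_h|\le|\log q_{h-3n}|+o(h)$. Iteration gives $\log q_h=o(h)$.
\end{proof}

\subsection{The sharp comparison}

For $j\in[n,2n]$, let $\lambda_{h,j}$ be a median of $\tilde\ell_I/\ell_I$ for a window of level $j$, conditioned to be standard. Let $\lambda_h$ be a median of these numbers. It does not depend on $T$, and $\lambda_h=2^{o(h)}$ by Lemma~\ref{lem:rough}.

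\begin{theorem}\label{thm:compare}
For every $A$ there is $\delta>0$ such that, for large $h$ and each $T$, it is likely that
\[
\sup_{s,t\in[0,T]}\bigl|\tilde d(s,t)-\lambda_hd(s,t)\bigr|\le2^{-\delta h}\alpha_h .
\]
\end{theorem}

\begin{proof}
Select the standard windows with $\tilde\ell_I\le\lambda_h\ell_I$. This has probability at least $p$ for at least half of the levels in $[n,2n]$. We prove the upper bound on $\tilde d$. The lower bound follows by exchanging the schemes, since $\lambda_h$ is a median.

\emph{Step 1: good indices.} In Lemma~\ref{lem:steps}, with $m=2n$, give a step of level $k$ the weight $1+Y_J/a_k$, where $J$ is the union of the blocks contained in the step. Use the filtration generated by $W$ and the completed blocks. The weight has a bounded exponential moment, by \eqref{eq:tail}, subadditivity and the exponential tail of the duration of a step. The two incomplete blocks add at most $2h^2a_{5n}\le a_{2n}$ to $Y$.

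Combine this with \eqref{eq:regularity}, Proposition~\ref{prop:many} and a union bound. For some $M$ and $d_0$, it is likely that each $z\in2^{-5n}\Z^3\cap B(0,h)$ has at least $n/4$ indices $i\in[n,2n-d_0]$ with the following two properties.
\begin{enumerate}
\item The ball $B(z,2^{-i})$ has a barrier of selected windows of level $i+d_0$, and its annulus does not contain $W_T$.
\item The sum of $Y_J+2$ over the steps $J$ of level at least $i-2$, restricted to $[0,T]$, is at most $Ma_i$.
\end{enumerate}

\emph{Step 2: porosity.} Let $L=d(s,t)\le Ch^2a_0$. Parametrize a geodesic $\pi$ by $[0,L]$, with one piece on each unit interval. For any time interval $J$, the parameters at which $\pi$ lies in $X(J)$ form a set of diameter at most $Y_J+2$. Otherwise $\pi$ could be shortened. By (ii), $\pi$ therefore spends parameter length at most $Ma_i$ in $B(z,3\cdot2^{-i})$.

Assume for now that $L>2Ma_n$. Fix $x\in[0,L]$ and a centre $z$ nearest to $\pi(x)$. For each index $i$ from Step 1, the geodesic leaves $B(z,3\cdot2^{-i})$ within parameter distance $Ma_i$ of $x$. By Lemma~\ref{lem:traversal}, the interval $[x-Ma_i,x+Ma_i]$ contains a traversal of a selected core, of parameter length at least $ca_i$.

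From all these traversals choose a family with disjoint interiors, greedily in order of decreasing length rounded to a power of two. Each traversal meets a chosen one of at least half its length. Let $O$ be the union of the interiors of the chosen intervals, and let $E=[0,L]\setminus O$. For each $x\in E$ and at least $n/4$ indices $i$, the set $O$ contains an interval of length $ca_i$ within distance $Ca_i$ of $x$.

Let $\mathcal Q$ be a Whitney decomposition of $O$. By \eqref{eq:regularity}, the $a_i$ decay geometrically. So there is $M'$ such that
\[
f:=\sum_{Q\in\mathcal Q}\mathbf 1_{M'Q}\ge cn\qquad\text{on }E.
\]
For $g\ge0$, disjointness of the $Q$ gives $\int fg\le M'\int_0^Lg^*$, where $g^*$ is the uncentred maximal function. By duality, $\|f\|_q\le CM'qL^{1/q}$ for $q\ge2$. Markov's inequality with $q$ a small multiple of $n$ gives
\begin{equation}\label{eq:porous}
|E|\le2^{-c_1n}L,
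\end{equation}
where $c_1>0$ depends only on $A$.

\emph{Step 3: replacement.} The number $k$ of chosen traversals is at most $Ch^2a_0/a_{2n}$. Label the endpoints of each by times in its terminals. For a traversal of parameter length $y$, these labels are at $\tilde d$-distance at most
\[
\tilde\ell_I+2h^2\tilde a_{5n}\le\lambda_h\bigl(y+2+2h^2a_{5n}\bigr)+2h^2\tilde a_{5n}.
\]
For the $k+1$ gaps, use \eqref{eq:rough}. Since $\lambda_h$ and the ratios $\tilde a_j/a_j$, $j\le5n$, are $2^{o(h)}$, we obtain
\[
\tilde d(s,t)\le\lambda_hL+2^{\eta n+o(h)}\bigl((k+1)a_{3n}+|E|\bigr)
\le\lambda_hL+2^{\eta n+o(h)}\bigl(2^{-n/2}+2^{-c_1n}\bigr)a_0,
\]
by \eqref{eq:regularity} and \eqref{eq:porous}. If $L\le2Ma_n$, then \eqref{eq:rough} gives $\tilde d(s,t)\le2^{\eta n-n/2+o(h)}a_0$ directly. Choose $\eta<\min\{c_1,1/2\}$, and recall that $n=\lfloor\kappa h\rfloor$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

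In this section we deduce the power laws from Theorem~\ref{thm:compare}, and then prove covariance and the strict inequality.

\subsection{Power laws and the limiting metric}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a scheme, let $m(N)$ be the expected distance between the endpoints of a path with $N$ cells. By Lemma~\ref{lem:regular}, $m(N)\asymp\alpha_h$ for $N\in[4^h,4^{h+1}]$. Take expectations in Theorem~\ref{thm:compare} with $T=N4^{-h}$, and use \eqref{eq:tail} on the exceptional event. This gives
\[
\tilde m(N)/m(N)=\lambda_h\bigl(1+O(2^{-ch})\bigr)\qquad(4^h\le N\le4^{h+1}).
\]
The value $N=4^{h+1}$ lies in two consecutive ranges. Hence $\lambda_{h+1}/\lambda_h=1+O(2^{-ch})$, and there is $\lambda\in(0,\infty)$ with
\begin{equation}\label{eq:lambda}
\lambda_h=\lambda+O(2^{-ch}),\qquad\tilde m(N)/m(N)=\lambda+O(N^{-c}).
\end{equation}

\emph{The Euclidean schemes.} Compare (E$_1$) with (E$_\mu$), and call the limit $\lambda(\mu)$. Brownian scaling gives $\tilde m(N)=m(N/\mu^2)$. So $\lambda(\mu)$ is multiplicative. It is also nonincreasing, and hence $\lambda(\mu)=\mu^{-\gamma}$ for some $\gamma$. Taking $\mu=2$ in \eqref{eq:lambda} gives $m(4^h)=c2^{\gamma h}(1+O(2^{-ch}))$. Thus $\alpha_h\asymp2^{\gamma h}$, and $\gamma>0$ by \eqref{eq:regularity}.

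Apply Theorem~\ref{thm:compare} with $T=1$, $A=5$ and each $\mu\in[1,2]\cap2^{-h}\Z$. Use the monotonicity of $\cN_\eps$ between these values. With probability at least $1-C2^{-4h}$,
\[
\sup_{\mu\in[1,2]}\ \sup_{x,y\in K}\bigl|(\mu2^{-h})^\gamma\cN_{\mu2^{-h}}(x,y;K)-2^{-\gamma h}\cN_{2^{-h}}(x,y;K)\bigr|\le C2^{-ch}.
\]
So $\eps^\gamma\cN_\eps$ converges uniformly to a pseudometric $D$ on $K$, almost surely with error $O(\eps^c)$. For each fixed $\eps$, the error is at most $C\eps^c$ outside an event of probability $C\eps^4$.

\emph{The two graphs.} Now compare (E$_1$) with (B) and with (S), and call the limits $c_{\rm B}$ and $c_{\rm S}$. Given $N$, write $N=T4^h$ and rescale $[0,T]$ to $[0,1]$. The mesh of (E$_1$) becomes $N^{-1/2}$. Theorem~\ref{thm:compare}, \eqref{eq:lambda} and Lemma~\ref{lem:coupling} give (iii) with exponent $\gamma/2$. For (B) the failure probability is $O(N^{-2})$, so the Borel--Cantelli lemma gives (ii) with exponent $\gamma/2$.

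The tail bound \eqref{eq:tail} then gives (iv), and Lemma~\ref{lem:regular} gives $m_p>0$. In particular, $\E d_N(0,1)\asymp N^{\gamma/2}$. By \cite[Theorem 1.1]{S}, $\gamma=2\theta=\gamma_3$.

\emph{Properties of $D$.} By \eqref{eq:tail} and Fatou's lemma,
\[
\E\sup_{|s-t|\le4^{-j}}D(W_s,W_t)\le Cj2^{-\gamma j}.
\]
So $D$ is continuous on $K\times K$.

Fix a ball $B(z,r)$ with rational centre and radius. Use Corollary~\ref{cor:barrier} with standard windows, and then Lemma~\ref{lem:traversal}. For every $\eta>0$ there is $c>0$ such that, for all large $h$, with probability at least $1-\eta$, every curve in $K$ from $B(z,r/2)$ to the complement of $B(z,3r)$ has at least $c2^{\gamma h}$ pieces. So these two sets are almost surely at positive $D$-distance.

Hence $D$ is a metric, and by compactness it induces the Euclidean topology. Midpoints of optimal chains converge along subsequences to $D$-midpoints, so $D$ is geodesic.
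\end{proof}

\subsection{M\"obius covariance}

\begin{proof}[Proof of Theorem~\ref{thm:cov}]
We use only the pathwise statement in Theorem~\ref{thm:main}(i). Write $\gamma=\gamma_3$, and let $D_\Phi(x,y)$ be the infimum in the theorem.

Given $\eta>0$, choose $r$ so that, on each ball $B(x,2r)$ with $x\in K$, the map $\Phi$ multiplies distances by a factor within $e^{\pm\eta}$ of $|\Phi'(x)|$. Choose $\beta>0$ so that $D(x,y)\le3\beta$ implies $|x-y|<r$.

For the upper bound, divide a nearly optimal curve at points $x_k$ into segments of $D$-length at most $\beta$. Join $x_k$ to $x_{k+1}$ by an optimal chain with mesh $\eps e^{-\eta}/|\Phi'(x_k)|$. By uniform convergence, for small $\eps$ this chain stays in $B(x_k,2r)$. So $\Phi$ maps it to a chain with mesh $\eps$. Therefore
\[
\limsup_{\eps\downarrow0}\eps^\gamma\cN_\eps(\Phi(x),\Phi(y);\Phi(K))\le e^{\gamma\eta}\sum_k|\Phi'(x_k)|^\gamma D(x_k,x_{k+1})\le e^{C\eta}D_\Phi(x,y).
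\]

For the lower bound, pull back an optimal chain with mesh $\eps$. Put $x_0=x$. Let $x_{k+1}$ be the first subsequent endpoint of a piece at $D$-distance at least $\beta$ from $x_k$, or $y$ if there is none. The pieces between $x_k$ and $x_{k+1}$ lie in $B(x_k,2r)$ and have diameter at most $\eps e^\eta/|\Phi'(x_k)|$. So their number is at least
\[
\eps^{-\gamma}\bigl(e^{-\gamma\eta}|\Phi'(x_k)|^\gamma D(x_k,x_{k+1})-o(1)\bigr).
\]
By the upper bound, the number of points $x_k$ stays bounded as $\eps\downarrow0$. The $D$-geodesic from $x_k$ to $x_{k+1}$ lies in $B(x_k,r)$. Summing gives a lower limit of at least $e^{-C\eta}D_\Phi(x,y)$. Now let $\eta\downarrow0$.
\end{proof}

\subsection{Comparison with cut points}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
The set of cut times is closed in $(0,1)$ and almost surely contains no rational time. By (L2), it has at least two points with positive probability. So there are $\rho,\eta>0$ such that, with positive probability, $[0,1]$ has consecutive cut times $\rho<\sigma<\tau<1-\rho$ with
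\[
\tau-\sigma\ge\eta,\qquad D(W_\sigma,W_\tau)\ge\eta .
\]
Select the windows whose rescaled path has this property.

If a selected window of level $j$ is a link of $[0,1]$, its two cut times are consecutive cut times of $[0,1]$. Optimal chains between their positions may be taken in the range between these times. By scaling, their $D$-distance is therefore at least $\eta4^{-j\theta}$. A given pair of consecutive cut times arises in this way from boundedly many windows, since their time difference lies in $[\eta4^{-j},4^{-j}]$.

A geodesic from $W_0$ to $W_1$ passes through all cut points in order. So Lemma~\ref{lem:links}(i) gives
\[
\infty>\E D(W_0,W_1)\ge c\sum_{j\ge1}4^{j(1-\zeta)}4^{-j\theta}.
\]
Hence $\theta>1-\zeta$, which is the claim.
\end{proof}

\section{Further questions}\label{sec:questions}

We end with three problems that our argument does not settle.

\begin{question}
Is $\gamma_3<3/2$, as the simulations in \cite{SLD} indicate?
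\end{question}

\begin{question}
Is the $D$-geodesic from $W_0$ to $W_1$ unique, and is its $D$-length a constant multiple of its $\gamma_3$-dimensional Minkowski content?
\end{question}

\begin{question}
Does the planar Brownian range contain curves of dimension one? Our proof uses transience both in Lemma~\ref{lem:lattice} and in bounding the number of passages, and gives no information in that case.
\end{question}

\end{document}
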